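\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ngl}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Existence and Classification of Crack Tips in Phase-Field Fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{phase-field fracture, Ambrosio--Tortorelli energy, entire minimisers, stress intensity factor, convergence rates}

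\begin{abstract}
Asymptotic derivations of Griffith's law from phase-field models presuppose a solution on the whole plane that describes the end of a semi-infinite damage band. We prove that such a solution exists for the anti-plane Ambrosio--Tortorelli energy. We then show, with no assumption of symmetry or growth, that every non-trivial entire minimiser is of this kind: it approaches a single sharp crack at an algebraic rate, and its stress intensity factor is Griffith's.
\end{abstract}
\maketitle

\section{Introduction}

Brittle fracture is routinely simulated with phase-field models, in which a crack is smeared into a band of damaged material of width $\eps$ \cite{BFM,PAMM}. Their mathematical basis is the $\Gamma$-convergence theorem of Ambrosio and Tortorelli \cite{AT}, which identifies the energy per unit length of the band as $\eps\to0$. That theorem does not describe the end of the band, which carries a vanishing share of the energy but is the place where the crack advances.

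The end of the band is governed by a \emph{tip problem}. It is posed on the whole plane, with a square-root far field whose amplitude is the stress intensity factor. Hakim and Karma \cite[Section 4]{HK} obtain laws of crack motion by perturbing a stationary solution of such a problem, whose existence at Griffith's threshold they take as given. Sicsic and Marigo \cite{SM} recover Griffith's law by a separation of scales in which the structure of the band is assumed. Rigorous work has addressed macroscopic limits of critical points \cite{BMR,BRR} and energy release rates for evolutions \cite{MN}. We know of no proof that the tip problem has a solution.

The sharp-crack counterpart is now understood. Bonnet and David \cite{BD} proved that the straight crack at Griffith's threshold minimises the Mumford--Shah energy in the plane. De Giorgi's conjecture that it is the only non-constant minimiser was settled recently, together with the Mumford--Shah conjecture; see Deangelis \cite{De} and also \cite{OA}.

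In this paper we solve the tip problem in anti-plane shear, for a family of energies containing the two standard models AT1 and AT2, and we prove a diffuse version of De Giorgi's conjecture. A non-trivial entire minimiser exists. Every such minimiser has exactly one damage band at infinity, the band has a limiting direction, and the stress converges at an algebraic rate to that of the Griffith crack. These minimisers are also the profiles seen when minimisers in a bounded body are magnified at a crack tip.

The sharp classification is an input to the proof, and three further difficulties have to be overcome. First, straight lines and triple junctions are possible sharp limits, and must be excluded at infinity. Second, the tip has to be followed from the scale of the body down to the scale $\eps$, where no bound on the displacement survives. Third, a band that looks straight at every large scale could still spiral. For sharp cracks at small scales, spiralling was excluded in \cite{AM,DFG}. We exclude it at infinity by combining approximate forms of Bonnet's monotonicity formula \cite{Bo} and of a lower bound for the elastic energy on circles. For sharp cracks a bound of this type is used in \cite{Fi}, and the conservation law behind it appears in \cite{HK,SM}.

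The closest results for diffuse interfaces concern triple junctions of the Allen--Cahn system \cite{AG,SS,Ge}. As in \cite{SS}, our entire solution is a limit of minimisers on growing discs, recentred at suitable points.

\medskip
\noindent\textbf{Outline:} Section \ref{main} introduces the model and states the results, and Section \ref{conclusion} discusses their scope. The proofs are collected in Section \ref{proofs}. Sections \ref{pre} and \ref{p-comp} develop a compactness theory, Section \ref{p-far} analyses the far field, and Section \ref{p-conv} constructs the solution.

\section{Main results}\label{main}

\subsection{Motivation}
In anti-plane shear, the energy of a displacement $u$ with crack $K$ is, in suitable units, the Mumford--Shah energy
\[
MS(u,K;A)=\int_{A\setminus K}|\nabla u|^2+\Hm(K\cap A).
\]
For $u\in SBV$ we take for $K$ the jump set $J_u$ and write $MS(u;A)$. The field near the tip of the crack $K_*=(-\infty,0]\times\{0\}$ is $k\sqrt r\sin\frac\theta2$, where $|\theta|<\pi$ and $k$ is the rescaled stress intensity factor. The energy release rate is $\pi k^2/2$, so Griffith's threshold corresponds to
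\[
U=k_*\sqrt r\sin\tfrac\theta2,\qquad k_*=\sqrt{2/\pi}.
\]

The phase-field energy involves a second unknown $v\in[0,1]$, equal to $1$ in sound material:
\begin{equation}\label{energy}
E_\eps(u,v;A)=\int_A v^2|\nabla u|^2+\eps|\nabla v|^2+\frac{W(v)}{\eps},\qquad W(v)=\Big(\frac{p+2}{8}\Big)^2(1-v)^p .
\end{equation}
We fix $p\in[1,2]$. The cases $p=1$ and $p=2$ are AT1 and AT2, and the prefactor makes the toughness equal to $1$. The \emph{rescaling by $\rho$ about $x$},
\[
\big(\rho^{-1/2}u(x+\rho\,\cdot),\ v(x+\rho\,\cdot)\big),
\]
turns $E_\eps$ into $\rho E_{\eps/\rho}$. Taking $\rho=\eps\to0$ at a crack tip leads to the energy $E_1$ on $\R^2$, with the far-field condition
\begin{equation}\label{far}
u=k\sqrt r\sin\tfrac\theta2+o(\sqrt r),\qquad v\to1\qquad\text{as }r\to\infty,
\end{equation}
uniformly in every sector $|\theta|\le\theta_0<\pi$. This is the tip problem, and $k>0$ is one of its unknowns. The residual stiffness often added to $v^2$ tends to zero with $\eps$, so it does not appear.

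\subsection{Phase-field kinematics}
The displacement may jump where $v=0$. We call $(u,v)$ \emph{admissible} in an open set $\Omega$ if $v\in H^1_\loc(\Omega;[0,1])$, $u:\Omega\to\R$ is measurable, $v\arctan u\in H^1_\loc(\Omega)$, and the energy is locally finite. Here $\nabla u$ is the approximate gradient on $\{v>0\}$, and $v\nabla u=0$ elsewhere. The condition on $v\arctan u$ amounts to asking that $u$ be locally absolutely continuous on $\{v>0\}$ along almost every line.

\begin{definition}
An admissible pair is a \emph{minimiser} of $E_\eps$ in $\Omega$ if, for every open $A\Subset\Omega$, it minimises $E_\eps(\cdot\,;A)$ among admissible pairs that agree with it outside a compact subset of $A$. An \emph{entire minimiser} is a minimiser of $E_1$ in $\R^2$. It is \emph{trivial} if $v\equiv1$ and $u$ is constant.
\end{definition}

We write $s=\eps|\nabla v|^2+W(v)/\eps$, and introduce the elastic, surface and total energies and the damage set,
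\[
D(A)=\int_Av^2|\nabla u|^2,\qquad S(A)=\int_As,\qquad E=D+S,\qquad Z=\{v\le\tfrac12\}.
\]
For a minimiser, $v$ is continuous by Lemma \ref{basic}, so $Z$ is closed.

\subsection{Analysis of the model}

\begin{theorem}[Existence]\label{exist}
There is a non-trivial entire minimiser.
\end{theorem}

This is proved in Section \ref{p-conv}. The next result describes all entire minimisers at infinity.

\begin{theorem}[Classification]\label{class}
There is $\beta=\beta(p)>0$ with the following property. Let $(u,v)$ be a non-trivial entire minimiser. After an isometry of the plane, and possibly a change of sign of $u$:
\begin{enumerate}
\item[(i)] the far-field condition \eqref{far} holds with $k=k_*$;
\item[(ii)] $D(B_R)/R\to1$ and $S(B_R)/R\to1$ as $R\to\infty$;
\item[(iii)] there is a constant $C$ such that, for all $R\ge1$,
\[
\frac1R\int_{B_R}|v^2\nabla u-\nabla U|^2\le CR^{-\beta},\qquad
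\sup_{x\in Z\cap B_R}\frac{\dist(x,K_*)}{R}\le CR^{-\beta}.
\]
\end{enumerate}
\end{theorem}

The proof occupies Section \ref{p-far}. Together, the two theorems determine the admissible stress intensity factors.

\begin{corollary}[Griffith's criterion]\label{griffith}
Let $k>0$. An entire minimiser satisfying \eqref{far} exists if and only if $k=\sqrt{2/\pi}$.
\end{corollary}

\subsection{Approximation}
Our last result justifies the limit by which the tip problem was derived.

\begin{theorem}[Inner limit]\label{inner}
Let $\eps_n\to0$, and let $(u_n,v_n)$ be minimisers of $E_{\eps_n}$ in a disc $\Omega$, with $u_n$ uniformly bounded and $u_n\to f$ in $L^1$. Suppose that near $x_0\in\Omega$ the set $\overline{J_f}$ is a $C^1$ arc ending at $x_0$. Then there are points $x_n\to x_0$ and a non-trivial entire minimiser $(u,v)$ such that, along a subsequence,
\begin{align*}
v_n(x_n+\eps_n\,\cdot)&\to v&&\text{locally uniformly and in }H^1_\loc(\R^2),\\
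\eps_n^{1/2}(v_n\nabla u_n)(x_n+\eps_n\,\cdot)&\to v\nabla u&&\text{in }L^2_\loc(\R^2).
\end{align*}
\end{theorem}

We prove this in Section \ref{p-conv}, and deduce Theorem \ref{exist} by applying it to a finite cell clamped to an approximation of $U$. Cells clamped to the continuum crack field, with $k$ as a parameter, are used for lattice cracks in \cite{BHO}.

\section{Conclusion and discussion}\label{conclusion}

For anti-plane minimisers, a single semi-infinite band, its limiting direction and the square-root far field all follow from minimality, so none of them needs to be postulated. We record what these results leave open.

\subsection{Other fracture models}
The proof uses the classification of sharp minimisers for scalar displacements, and it uses the quadratic degradation $v^2$ in the construction of competitors. It therefore covers neither plane elasticity nor the degradation function of \cite{HK}.

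\subsection{Uniqueness of the profile}
Theorem \ref{class} determines the far field. We do not prove that the profile near the tip is unique up to the symmetries of the energy, or that it is mirror symmetric. We have not optimised $\beta$.

\subsection{Critical points}
Corollary \ref{griffith} concerns minimisers with no irreversibility constraint. It makes no claim about other critical points, or about constrained equilibria with $k<k_*$.

\section{Proofs}\label{proofs}

\subsection{Preliminaries}\label{pre}
We use two results from the literature. The first is the Ambrosio--Tortorelli theorem \cite{AT}; for general $W$ see \cite{Br}.

\begin{theorem}\label{AT}
Let $B$ be a disc and let $\eps_n\to0$.
\begin{enumerate}
\item[(i)] If $(u_n,v_n)$ are admissible and $\|u_n\|_\infty+E_{\eps_n}(u_n,v_n;B)$ is bounded, then a subsequence of $u_n$ converges in $L^1$ to some $f\in SBV(B)$. For every open $A\subset B$,
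\[
\int_A|\nabla f|^2\le\liminf D_n(A),\qquad \Hm(J_f\cap A)\le\liminf S_n(A).
\]
\item[(ii)] If $f\in SBV(B)$ is bounded and $MS(f;B)<\infty$, there are admissible $(f_n,w_n)\in H^1(B)^2$ with $\|f_n\|_\infty\le\|f\|_\infty$, $f_n\to f$ in $L^1$ and $E_{\eps_n}(f_n,w_n;B)\to MS(f;B)$.
\end{enumerate}
\end{theorem}

Part (i) is usually stated for $H^1$ pairs and for the sum of the two terms. For bounded $u$ and small $\eta>0$, the pair $\big(u\min(v/\eta,1),(v-\eta)_+/(1-\eta)\big)$ lies in $H^1$, and its energy density exceeds that of $(u,v)$ by a factor of at most $(1-\eta)^{-2}$. This covers admissible pairs. Multiplying $u_n$ by a large or a small constant separates the two terms.

Next, let $K\subset\R^2$ be closed and rectifiable, with positive length in every open disc that meets it. Let $u\in H^1_\loc(\R^2\setminus K)$, with $MS(u,K;\cdot)$ finite on bounded sets. Following \cite{Bo}, we call $(u,K)$ a \emph{global minimiser} if its energy in any disc $B$ cannot be lowered by a pair $(u',K')$ with two properties: it agrees with $(u,K)$ outside a compact subset of $B$, and points outside $B\cup K$ that are separated by $K$ are separated by $K'$.

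\begin{theorem}[\cite{Bo,BD,DL,De}]\label{MS}
A global minimiser is of one of two kinds. Either $u$ is locally constant and $K$ is empty, a line or a propeller (three half-lines meeting at $120^\circ$), or $(u,K)$ is a cracktip, that is, the image of $(\pm U+\mathrm{const},K_*)$ under an isometry. Moreover, $U$ minimises $MS$ among $SBV$ functions that agree with it outside a compact set.
\end{theorem}

See \cite{Da,DF} for accounts of the earlier parts. The last step, in \cite{De}, is formulated for blow-up limits. It concerns the case where $\R^2\setminus K$ is connected. There the separation condition is void, and the argument uses only the resulting unconstrained minimality. The centre of a propeller and the end of a half-line will both be called the \emph{vertex}.

We write $T_N$ for truncation at $\pm N$, and $\partial_r,\partial_\theta$ for derivatives along the unit vectors $e_r,e_\theta$. Set
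\[
G(t)=\tfrac12(1-t)^{1+p/2},\qquad\text{so that}\qquad |G'|=2\sqrt W,\qquad G(t)+(1-t)^2\le CW(t).
\]
In particular $s\ge|\nabla G(v)|$. Let $I$ be a segment or an arc of a generic line or circle, with endpoints $a,b\in\{v>0\}$, and let $\partial_I$ be the derivative along $I$. The Cauchy--Schwarz inequality and the bound $2G(t)\ge1-2t$ give
\begin{equation}\label{slice}
\begin{gathered}
|u(a)-u(b)|\,\min_Iv\le\Big(|I|\int_Iv^2|\nabla u|^2\Big)^{1/2},\\
\int_I|\partial_IG(v)|\ge1-G(v(a))-G(v(b))-2\min_Iv .
\end{gathered}
\end{equation}

\subsection{Compactness proofs}\label{p-comp}
In this subsection constants depend only on $p$, unless stated otherwise.

\begin{lemma}\label{basic}
Let $(u,v)$ be a minimiser of $E_1$ in $\Omega$.
\begin{enumerate}
\item[(a)] $E(B_r(x))\le Cr$ if $r\ge1$ and $B_{r+2}(x)\subset\Omega$.
\item[(b)] $v$ is continuous, and $\|v\|_{C^{0,\alpha}(B_1(x))}\le C$ for some $\alpha>0$ if $B_5(x)\subset\Omega$.
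\item[(c)] $\dv(v^2\nabla u)=0$, and $u$ is continuous on $\{v>0\}$. If $B_r(x)\subset\Omega\setminus Z$, the oscillation of $u$ on $B_{r/2}(x)$ is at most $CD(B_r(x))^{1/2}$.
\item[(d)] If $\Omega=\R^2$ and $N>0$, then for almost every $r$
\begin{gather}
\int_{\partial B_r}v^2\partial_ru=0,\qquad D(B_r\cap\{|u|\le N\})=\int_{\partial B_r}v^2\,T_Nu\,\partial_ru,\label{outer}\\
\int_{\partial B_r}v^2\big(2\partial_ru\,\nabla u-|\nabla u|^2e_r\big)=\int_{\partial B_r}\big(s\,e_r-2\partial_rv\,\nabla v\big).\label{force}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $d=\dist(\cdot,\partial B_r(x))$. Compare with the pair equal to $(0,\min(1,d))$ inside the disc and to $(u,\min(v,d))$ outside.

(b) For $r\le1$ put $a^2=r\int_{\partial B_r}(v^2|\partial_\theta u|^2+|\partial_\theta v|^2)$, so that $v$ oscillates by at most $3a$ on the circle. If its minimum there is at most $3a$, extend $u$ and $v$ into the disc homogeneously, of degrees $0$ and $1$. Otherwise $\max v\le2\min v$ on the circle, and we extend both harmonically. In either case
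\[
E(B_r)\le C(a^2+r^2)\le Cr\frac{d}{dr}E(B_r)+Cr^2 .
\]
Hence $E(B_r)\le Cr^{2\alpha}$ about every centre, and Morrey's lemma applies.

(c), (d) For compactly supported Lipschitz $\chi$, vary $u$ by $\chi$ and by $\chi T_Nu$. This gives the equation and \eqref{outer}. The rest of (c) is the De Giorgi estimate. Inner variations along the fields $\chi(|x|)e_i$ give \eqref{force}.
\end{proof}

The next lemma glues two pairs whose displacements are close only in measure.

\begin{lemma}\label{glue}
Let $0<\eps,\delta\le1$ and $\delta<\rho$, and put $A=B_\rho\setminus\overline B_{\rho-\delta}$. Let $(u,v)$ be a minimiser of $E_\eps$ near $\overline B_\rho$, and let $(u',v')$ be admissible in $B_\rho$. With $m=\min(v,v')$ and $\phi=\min(|u-u'|,1)$,
\[
E_\eps(u,v;B_\rho)\le E_\eps(u',v';B_\rho)+CE_\eps(u,v;A)+CE_\eps(u',v';A)+\frac C{\delta^2}\int_A\big(m\phi+|v-v'|\big).
\]
\end{lemma}

\begin{proof}
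Use $(u',v')$ in $B_{\rho-\delta}$, and divide $A$ into four annuli of equal width, numbered outwards. In the first, keep $u'$ and interpolate linearly from $v'$ to $m$. In the second, keep $m$ and interpolate from $u'$ to $u''=u'+T_1(u-u')$. In the fourth, keep $u$ and interpolate from $m$ to $v$.

In the third, choose an annulus $A'$ of width $h$ comparable to $\min(\eps,\delta)$ with $\int_{A'}m\phi\le Ch\delta^{-1}\int_Am\phi$. Let $\zeta$ be a radial cut-off supported in $A'$ and equal to $1$ on its middle third. Use the phase field $m(1-\zeta\phi)$, and switch from $u''$ to $u$ on the middle circle. The result is admissible, because near that circle $u''=u$ wherever the phase field is positive.

We have $m|\nabla\phi|\le v|\nabla u|+v'|\nabla u'|$ and $W(m(1-\zeta\phi))\le W(v)+W(v')+Cm\phi$. So, apart from a multiple of the two energies, $A'$ contributes at most
\[
C(\eps h^{-2}+\eps^{-1})\int_{A'}m\phi\le C\delta^{-2}\int_Am\phi .
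\]
The linear interpolations contribute at most $C\delta^{-2}\int_A(m\phi+|v-v'|)$ in the same sense.
\end{proof}

We now adapt the decay argument of De Giorgi, Carriero and Leaci \cite{DCL}. Fix $\vartheta=1/32$, so that $4\vartheta^2<\vartheta^{3/2}$.

\begin{lemma}\label{decay}
There are $c_0>0$ and $r_0\ge5$ with the following property. If $(u,v)$ is a minimiser of $E_1$ in $B_r(x)$, with $r\ge r_0$ and $E(B_r(x))\le c_0r$, then $x\notin Z$ and
\[
E(B_\rho(x))\le C(\rho/r)^{3/2}E(B_r(x))\qquad\text{for }r_0\le\rho\le r .
\]
\end{lemma}

\begin{proof}
It suffices to prove $E(B_{\vartheta r}(x))\le\vartheta^{3/2}E(B_r(x))$. Iteration then gives the estimate, and $x\notin Z$ follows from Lemma \ref{basic}(b) after decreasing $c_0$.

If this fails, rescaling gives minimisers of $E_{\eps_n}$ in $B_1$ with $\eps_n\to0$, $\omega_n=E_n(B_1)\to0$ and $E_n(B_\vartheta)>\vartheta^{3/2}\omega_n$. Subtract a median from $u_n$ and put $h_n=u_n/\sqrt{\omega_n}$. By Theorem \ref{AT}(i), the truncations of $h_n$ converge along a subsequence to functions with no jumps, median $0$ and Dirichlet integral at most $1$. By Poincar\'e's inequality, $h_n\to h\in H^1(B_1)$ almost everywhere. Moreover $\int_A|\nabla h|^2\le\liminf D_n(A)/\omega_n$ for open $A$.

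By Fatou's lemma there are $t\in(\frac12,1)$ and a subsequence for which the energy density has integral at most $3\omega_n$ over $\partial B_t$, and $h_n\to h$ almost everywhere on $\partial B_t$. On this circle $v_n\to1$ uniformly, so $h_n\to h$ weakly in $H^1$ and strongly in $H^{1/2}$.

Extend $u_n$ harmonically into $B_t$, and interpolate radially from $v_n$ to $1$ in a layer of width $\eps_n$. The layer has surface energy at most $C\eps_n\omega_n$. Thus $\limsup E_n(B_t)/\omega_n$ is at most the Dirichlet integral of the harmonic extension of $h$. Comparing with the lower bound, we find that $h$ is harmonic in $B_t$ and that $E_n(B_t)/\omega_n\to\int_{B_t}|\nabla h|^2$. Therefore
\[
\limsup E_n(B_\vartheta)/\omega_n\le\int_{B_\vartheta}|\nabla h|^2\le4\vartheta^2,
\]
a contradiction.
\end{proof}

The following is a phase-field counterpart of Bonnet's compactness theorem \cite{Bo}.

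\begin{prop}\label{comp}
Let $\Omega$ be a disc or $\R^2$, and let $\eps_n\to0$. Let $(u_n,v_n)$ be minimisers of $E_{\eps_n}$ in open sets that eventually contain each compact subset of $\Omega$. Along a subsequence:
\begin{enumerate}
\item[(a)] $Z_n$ converges locally in the Hausdorff sense to a closed set $K$. On each component of $\Omega\setminus K$ there are constants $c_n$ such that $u_n-c_n$ converges locally uniformly to a harmonic function $u$.
\item[(b)] $v_n^2\nabla u_n\rightharpoonup\nabla u$ in $L^2_\loc$, and $D_n\rightharpoonup|\nabla u|^2dx$ and $S_n\rightharpoonup\Hm|_K$ as measures.
\item[(c)] If the $u_n$ are uniformly bounded, we may take $c_n=0$, and then $K=\overline{J_u}$.
\item[(d)] If $\Omega=\R^2$, then $(u,K)$ is a global minimiser. If $K$ is a line or a propeller, the constants $c_n,c_n'$ of any two components satisfy $|c_n-c_n'|\to\infty$.
\end{enumerate}
\end{prop}

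\begin{proof}
{\it Step 1: lower bounds.} By Lemma \ref{basic}(a) we may assume that $D_n$, $S_n$ and $Z_n$ converge. Let $\mu=\lim E_n$. Lemma \ref{decay} gives
\begin{equation}\label{dens}
\mu(\overline B_r(x))\ge c_0r\qquad\text{for }x\in K,\ B_r(x)\Subset\Omega.
\end{equation}
Hence $\mu\ge c\Hm|_K$, and $K$ is Lebesgue null. Away from $K$ the equation for $u_n$ is uniformly elliptic and $v_n\to1$ in measure. This gives (a), the first claim of (b), and $\lim D_n\ge|\nabla u|^2dx$.

We may assume that the difference between the constants of any two components either converges or tends to $\pm\infty$. Group the components accordingly into classes $P_1,P_2,\dots$, use one sequence $c_n^j$ for $P_j$, and put $\ell=j$ on $P_j$.

The functions $T_N(u_n-c_n^j)$ converge to a function $u^{j,N}$, equal to $T_Nu$ on $P_j$ and to $\pm N$ on the other components. By Theorem \ref{AT}(i), $u^{j,N}\in SBV_\loc$ and
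\[
\lim S_n\ge\Hm|_J,\qquad J=\bigcup_{j,N\in\mathbb N}J_{u^{j,N}}\subset K .
\]
Since $1-|u^{j,N}|/N\to\one_{P_j}$ as $N\to\infty$, the perimeter measure of $P_j$ is at most $\Hm|_J$.

{\it Step 2: an upper bound.} Let $B\Subset\Omega$ be a disc with $\mu(\partial B)=0$. Let $f:B\to\R$ and $\ell':B\to\mathbb N$ agree with $u$ and $\ell$ near $\partial B$. Suppose that for every $N\in\mathbb N$ the functions
\[
f^N=T_Nf\,\one_{\{\ell'\le N\}},\qquad \ell^N=\ell'\,\one_{\{\ell'\le N\}}
\]
belong to $SBV(B)$, with jump sets contained, up to null sets, in a fixed $J'\subset B$. We claim that
\begin{equation}\label{upper}
\mu(B)\le\int_B|\nabla f|^2+\Hm(J').
\end{equation}

Assume that the right-hand side is finite. For $\Lambda>3N$ let $(f_n,w_n)$ be the sequence that Theorem \ref{AT}(ii) associates with $f^N+\Lambda\ell^N$. For $t\in(\Lambda/3,2\Lambda/3)$ define
\begin{align*}
v_n'&=w_n\min\big\{1,\big(\eps_n^{-1}\dist(f_n,t+\Lambda\mathbb Z)-1\big)_+\big\},\\
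u_n'&=f_n-\Lambda j+c_n^j\qquad\text{where }\Lambda(j-1)+t<f_n\le\Lambda j+t,
\end{align*}
with $c^j_n=0$ for unused indices. This pair is admissible. Its energy density can exceed that of $(f_n,w_n)$ only where $\dist(f_n,t+\Lambda\mathbb Z)<2\eps_n$. There it is at most
\[
2\eps_n|\nabla w_n|^2+C\eps_n^{-1}\big(w_n^2|\nabla f_n|^2+1\big).
\]
Each point lies in this set for a fraction at most $C\eps_n/\Lambda$ of the values of $t$. For some $t=t_n$ the added energy is therefore at most $C'/\Lambda$, with $C'$ independent of $N$, $\Lambda$ and large $n$.

Apply Lemma \ref{glue}, with $A$ the layer of width $\delta$ along $\partial B$. On $A\cap\{\ell\le N,\ |u|\le N\}$ we have $u_n-u_n'\to0$ in measure, and $v_n-v_n'\to0$ in $L^1$. Theorem \ref{AT}(i) on $B\setminus\overline A$ shows that $\limsup E_{\eps_n}(f_n,w_n;A)\le\int_A|\nabla f|^2+\Hm(J'\cap\overline A)$. Letting $n\to\infty$, $\Lambda\to\infty$, $N\to\infty$ and $\delta\to0$, in this order, proves \eqref{upper}.

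{\it Step 3: conclusion.} By Step 1, $(u,\ell,J\cap B)$ is allowed in \eqref{upper}. So both lower bounds are equalities. Since $\mu\ge c\Hm|_K$, we get $\Hm(K\setminus J)=0$, and (b) follows.

If $K$ has zero length in an open disc, then $u$ is an $H^1$ function there with divergence-free gradient. Then $\mu$ has a smooth density, and by \eqref{dens} the disc misses $K$. This also proves (c), where $J=J_u$.

For (d), let $(u',K')$ be a finite-energy competitor in a disc. Outside that disc, each component of $\R^2\setminus K'$ meets at most one component of $\R^2\setminus K$. Give it the label $\ell'$ of that component, or the label $1$ if there is none. By \cite[Proposition 4.4]{AFP}, $(u',\ell',K')$ is allowed in \eqref{upper} on a larger disc. Thus $(u,K)$ is a global minimiser.

Finally, suppose that two components of the complement of a line or propeller lie in one class, with values differing by $a$. Take a rectangle of length $\lambda$ and width $h$ along their common boundary, interpolate linearly across it, and cut along its two ends. The energy changes by $-\lambda+a^2\lambda/h+2h$. This is negative for $h=2a^2+1$ and large $\lambda$, contradicting \eqref{upper}.
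\end{proof}

From now on, a \emph{limit} of rescalings means a subsequential limit in the sense of Proposition \ref{comp}. Limits on $\R^2$ are described by Theorem \ref{MS}.

\begin{lemma}\label{off}
There is $\gamma\in(0,1)$ such that $1-v(x)\le Cd^{-\gamma}$ whenever $(u,v)$ is a minimiser of $E_1$ in $B_d(x)$ and $Z\cap B_d(x)=\emptyset$. For an entire minimiser and $1\le L\le R$,
\[
S\big(B_R\cap\{\dist(\cdot,Z)\ge L\}\big)\le CRL^{-\gamma}.
\]
\end{lemma}

\begin{proof}
As $d\to\infty$, every limit of rescalings by $\sqrt d$ about $x$ has $K=\emptyset$, and hence no energy. So Lemma \ref{decay} applies in $B_{\sqrt d}(x)$ for large $d$, and gives $E(B_{r_0}(x))\le Cd^{-1/4}$. Lemma \ref{basic}(b) turns this into the pointwise bound.

For a cut-off $\chi$ supported away from $Z$, the variation $v+t\chi^2(1-v)$ with $t\downarrow0$ gives
\[
\int\chi^2\big(2|\nabla v|^2+pW(v)\big)\le\int2\chi^2v(1-v)|\nabla u|^2+4\chi(1-v)\nabla v\cdot\nabla\chi .
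\]
Choose $\chi$ supported in $B_{2R}\cap\{\dist(\cdot,Z)\ge L/2\}$ with $|\nabla\chi|\le C/L$. Young's inequality, the pointwise bound and Lemma \ref{basic}(a) complete the proof.
\end{proof}

For $x\in Z$, call $(x,r)$ \emph{flat} if $Z\cap B_r(x)$ is within Hausdorff distance $r/100$ of a diameter of $B_r(x)$. Call it \emph{terminal} if the same holds with a radius in place of a diameter.

\begin{lemma}\label{prop}
There is $r_1$ such that the following holds for every minimiser of $E_1$ in $B_{r_1r}(x)$ with $r\ge r_1$.
\begin{enumerate}
\item[(a)] If $(x,r)$ is flat, then so is $(x,\rho)$ for $r/4\le\rho\le r/2$, and hence for $r_1\le\rho\le r/2$.
\item[(b)] If $(x,r)$ is terminal, then so is $(x',r/2)$ for some $x'\in Z\cap B_{r/10}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $r_1\to\infty$ and rescale by $r$ about $x$. The limit $K$ is a line, a half-line or a propeller containing $0$.

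In case (a), $K$ has no vertex in $B_{3/4}$. Indeed, a propeller centred there would leave the strip around the diameter, and a half-line ending there could not pass near both ends of the diameter. So $K\cap B_{3/4}$ is a diameter, and the conclusion holds along the sequence.

In case (b), $K\cap B_{1/20}$ cannot be a diameter, so $K$ has a vertex in $B_{1/20}$. As before it is not a propeller, so it is a half-line. Points of the damage sets that converge to its vertex satisfy the conclusion.
\end{proof}

\subsection{Proofs about the far field}\label{p-far}
Let $(u,v)$ be a non-trivial entire minimiser. Constants may now depend on it, but exponents do not. If $Z$ were empty, Lemma \ref{off} would give $v\equiv1$, and the harmonic function $u$ would be constant by Lemma \ref{basic}(a). We may therefore assume $0\in Z$. A \emph{blow-down} is a limit of rescalings by $R_n\to\infty$ about $0$.

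If $(x,r)$ is flat, its two \emph{banks} are the components of the set of points of $B_{r/2}(x)$ at distance more than $r/20$ from the approximating diameter. By Lemma \ref{basic}(a),(c), $u$ oscillates by at most $C\sqrt r$ on each bank. For $r/4\le\rho\le r/2$ the diameters at scales $\rho$ and $r$ make a small angle, so corresponding banks overlap. Summing a geometric series gives
\begin{equation}\label{banks}
|u(y)-u(y')|\le C\sqrt r
\end{equation}
whenever $y,y'$ lie in corresponding banks of $(x,r)$ and $(x,\rho)$, with $r_1\le\rho\le r/2$.

\begin{lemma}\label{blow}
Every blow-down is a cracktip with vertex $0$, and the constants $c_n$ are bounded. Moreover, there is $t_0>0$ such that
\begin{equation}\label{jump}
|u(y^+)-u(y^-)|\ge|x|^{1/2},\qquad |u(y^\pm)|\le C|x|^{1/2}
\end{equation}
whenever $x\in Z$, $|x|$ is large, $r_1\le\rho\le t_0|x|$, and $y^\pm$ lie in opposite banks of $(x,\rho)$. All such pairs $(x,\rho)$ are flat.
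\end{lemma}

\begin{proof}
Every blow-down has $0\in K$. Suppose that $0$ is not a vertex. For each small $t>0$ the pair $(0,tR_n)$ is then flat for large $n$. By \eqref{banks} with $\rho=r_1$, the values of $u$ on its two banks differ by at most $C+C\sqrt{tR_n}$. By Proposition \ref{comp}, this difference divided by $\sqrt{R_n}$ tends to infinity if $K$ is a line or a propeller. If $K$ is a half-line, its lower limit is bounded below by a positive number independent of $t$. For small $t$ we have a contradiction.

So each blow-down is a cracktip or a propeller with vertex $0$. The continuous function $S(B_r)/r$ can then accumulate only at $1$ and $3$, so all blow-downs are of one type. Let $\Theta(r)$ be the oscillation of $u$ on
\[
V_r=\{y\in B_r:\dist(y,Z)\ge r/10\}.
\]
If the blow-downs were propellers, Proposition \ref{comp} would give both $\Theta(r)/\sqrt r\to\infty$ and $\Theta(2r)-\Theta(r)=o(\sqrt r)$. These are incompatible. Hence they are cracktips, and $\Theta(r)\le C\sqrt r$ for large $r$. As $V_r$ meets $V_{2r}$, we get $|u|\le C\sqrt r$ on $V_r$, which bounds $c_n$.

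It follows that $(x,|x|/2)$ is flat for large $x\in Z$, and Lemma \ref{prop} gives flatness at smaller scales. For fixed small $t_0$ and large $|x|$, the values of $u$ on opposite banks of $(x,2t_0|x|)$ are $O(|x|^{1/2})$ and differ by at least $(2k_*-Ct_0)|x|^{1/2}$. Since $2k_*>1$, \eqref{banks} gives \eqref{jump} if $t_0$ is small enough.
\end{proof}

We call a sequence $(x_n,\rho_n)$ \emph{intermediate} if $x_n\in Z$, $\rho_n\to\infty$ and $\rho_n/|x_n|\to0$. Then $(x_n,\lambda\rho_n)$ is eventually flat for every $\lambda>0$. So every limit of the rescalings by $\rho_n$ about $x_n$ is a line through $0$. Let $\tau(x,\rho)$ be a unit vector that minimises $\int_{B_\rho(x)}|\partial_\tau v|^2$.

\begin{lemma}\label{band}
There is $\delta>0$ such that, for $x\in Z$ and $1/\delta\le\rho\le\delta|x|$,
\begin{equation}\label{morrey}
D(B_\rho(x))+\int_{B_\rho(x)}|\partial_{\tau(x,\rho)}v|^2\le C\big(1+\rho^{3/2}|x|^{-1/2}\big).
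\end{equation}
Along any intermediate sequence, the limit line and $\tau(x_n,\rho_n)$ are asymptotically parallel to $x_n$.
\end{lemma}

\begin{proof}
Let $(x,\rho)$ run through an intermediate sequence. We pass to subsequences freely, and all discs are centred at $x$. The constants below do not depend on the sequence. Consequently, by contradiction, the resulting bounds hold whenever $1/\delta\le\rho\le\delta|x|$ with $\delta$ small. Put
\[
\omega=D(B_\rho)+1+\rho^2/|x|,\qquad\text{so that }\omega=o(\rho).
\]

{\it Step 1: a good circle.} Let $3\eta=G(\frac12)-G(\frac34)$. We have $S(B_\rho\setminus B_{\rho/2})/\rho\to1$. Apply Fatou's lemma to the integrals of $s+\eta\rho\omega^{-1}v^2|\nabla u|^2$ over circles. This gives $t\in(\frac12,1)$ with
\begin{equation}\label{good}
\int_{\partial B_{t\rho}}s\le2+3\eta,\qquad\int_{\partial B_{t\rho}}v^2|\nabla u|^2\le C\omega/\rho .
\end{equation}
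Let $y^\pm$ be the two points of this circle farthest from the limit line. They lie in opposite banks of $(x,4\rho)$, and $v(y^\pm)\to1$ by Lemma \ref{off}. By \eqref{slice} and \eqref{jump}, the two half-circles from $y^+$ to $y^-$ contain points $z_1,z_2$ with $v(z_i)\to0$. On each half-circle $G(v)$ has variation at least $1-o(1)$.

Suppose that $v$ reached $\frac34$ between $z_i$ and another point of $Z$ on the same half-circle. This would add $6\eta$ to the variation, contradicting \eqref{good}. So $W(v)\ge W(\frac34)$ between the two points, and $Z\cap\partial B_{t\rho}$ lies within a distance $C_1$ of $\{z_1,z_2\}$.

The points $z_1,z_2$ are asymptotically antipodal. The chord joining them has length $l$ and direction $\tau$, and divides $B_{t\rho}$ into two caps $Q^\pm$. On the curved side of $Q^\pm$ let $g^\pm=u$, except within distance $2C_1$ of the $z_i$, where we continue $g^\pm$ by constants. Then $\rho\int|(g^\pm)'|^2\le C\omega$. Let $\mathcal N$ be the least total Dirichlet integral of functions on $Q^\pm$ with these values on the curved sides. We have $\mathcal N\le C\omega$.

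{\it Step 2: comparison with the chord.} Replace $u$ in the caps by the minimising functions. Replace $v$ in $B_{t\rho}$ by the radial interpolation to $1$ in a layer of unit width. By \eqref{good}, this layer has surface energy at most $C$. Then take the minimum of the phase field with $q(\dist(\cdot,F))$, where $F$ is the union of the chord and the discs $B_{3C_1}(z_i)$, and
\[
q=\min\{1,(1+1/\rho)q_0\},\qquad q_0'=\sqrt{W(q_0)},\quad q_0(0)=0 .
\]
The function $q'^2+W(q)$ has compact support, integral at most $\frac12+C/\rho$ and bounded first moment. The set $\{\dist(\cdot,F)=d\}$ has length at most $2l+C(1+d)$. Minimality and the coarea formula give
\begin{equation}\label{up}
E(B_{t\rho})\le l+\mathcal N+C .
\end{equation}

For a lower bound, slice $B_{t\rho}$ perpendicularly to the chord. Each $g^\pm$ oscillates by at most $C\sqrt\omega=o(|x|^{1/2})$. So, outside a set of slices of measure at most $C$, the values of $u$ at the two ends differ by at least $\frac12|x|^{1/2}$. Integrating \eqref{slice}, and using $\int_{\partial B_{t\rho}}G(v)\le C$, we find
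\begin{equation}\label{low}
\int_{B_{t\rho}}|\partial_{\tau^\perp}G(v)|\ge l-C-C\big(\rho^2D(B_\rho)/|x|\big)^{1/2}.
\end{equation}
Since $s\ge|\partial_\tau v|^2+|\partial_{\tau^\perp}G(v)|$, subtracting \eqref{low} from \eqref{up} gives
\begin{equation}\label{key}
D(B_{t\rho})+\int_{B_{t\rho}}|\partial_\tau v|^2\le\mathcal N+C+C\big(\rho^2D(B_\rho)/|x|\big)^{1/2}\le C\omega .
\end{equation}

{\it Step 3: decay.} We claim that, for suitable $C$ and $\delta$,
\begin{equation}\label{iter}
D(B_{\vartheta\rho})\le\vartheta^{3/2}D(B_\rho)+C(1+\rho^2/|x|)\qquad\text{for }1/\delta\le\rho\le\delta|x| .
\end{equation}
Otherwise there is an intermediate sequence with $D(B_{\vartheta\rho})>\vartheta^{3/2}D(B_\rho)$ and $1+\rho^2/|x|=o(\omega)$. Then \eqref{key} gives $D(B_{t\rho})\le\mathcal N+o(\omega)$.

Away from the limit line, the functions $(u(x+\rho\,\cdot)-u(y^\pm))/\sqrt\omega$ converge weakly in $H^1$ to functions $h^\pm$ on two half-discs of radius $t$. The rescaled caps are images of these half-discs under bi-Lipschitz maps with constants tending to $1$. The normalised data $g^\pm$ converge to the traces of $h^\pm$, weakly in $H^1$ and so strongly in $H^{1/2}$. Hence $\mathcal N/\omega$ tends to the least Dirichlet integral on the half-discs with these values on the semicircles.

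By lower semicontinuity, the $h^\pm$ attain this minimum and no energy is lost in the limit. Their even reflections are therefore harmonic. This gives $\limsup D(B_{\vartheta\rho})/\omega\le4\vartheta^2$, a contradiction.

Iterate \eqref{iter} downwards from $\rho=\delta|x|$, where $D(B_\rho)\le C\rho$. This bounds the first term in \eqref{morrey}. The bound on the second follows from \eqref{key} at radius $2\rho$, after decreasing $\delta$.

{\it Step 4: directions.} By \eqref{low}, Lemma \ref{basic}(a) and the Cauchy--Schwarz inequality, $\int_{B_\rho}|\nabla v|^2\ge c\rho$. For unit vectors $\tau,\tau'$ we have $|\tau\wedge\tau'||\nabla v|\le|\partial_\tau v|+|\partial_{\tau'}v|$. It follows that $\tau(x,\rho)$ is asymptotically parallel to the chord found at radius $2\rho$, and hence to the limit line. It also follows from \eqref{morrey} that
\[
|\tau(x,\rho)\wedge\tau(x,\rho')|\le C\big(\rho^{-1/2}+(\rho'/|x|)^{1/4}\big)\qquad\text{for }1/\delta\le\rho\le\rho'\le\delta|x| .
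\]
This holds first for $\rho'\le2\rho$, and then in general by summing over dyadic radii. So the limit direction does not depend on the choice of intermediate radii. If $\rho'/|x|\to0$ slowly enough, that direction is the direction of $x$, by Lemma \ref{blow}.
\end{proof}

We note two geometric consequences. First,
\begin{equation}\label{cone}
|z-x|\le2(|z|-|x|)+C\qquad\text{for }x,z\in Z,\quad|x|\le|z|\le4|x| .
\end{equation}
Indeed, along a sequence of counterexamples with $\rho=|z-x|\to\infty$ we would have $(|z|-|x|)/\rho\to1$. This follows from Lemma \ref{band} if $\rho/|x|\to0$, and from Lemma \ref{blow} if $\rho/|x|$ is bounded below.

Second, $\dist(Z,\partial B_r)$ is bounded. It is $o(r)$ by Lemma \ref{blow}. If it were unbounded, the nearest points and their distances would form an intermediate sequence, and the radial limit line would produce nearer points.

\begin{proof}[Proof of Theorem \ref{class}]
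Part (ii) follows from Lemma \ref{blow}, since $\int_{B_1}|\nabla U|^2=1$. Write $D(r)=D(B_r)$.

Call a function $\ngl(r)\ge0$ \emph{negligible} if $\int_R^{2R}\ngl\le CR^{1-\beta}$ for some $\beta\in(0,1)$ and all large $R$. We allow $\ngl$ and $\beta$ to change from line to line. If $H\ge0$ has bounded means over the intervals $(R,2R)$, then $\sqrt{\ngl H}$ is negligible. This applies to $H=1$, to $H=D'$ and to $H=\int_{\partial B_r}s$.

{\it Step 1: splitting the circles.} For large $R=2^i$ put $L=R^{1/3}$. Divide $[R,2R)$ into intervals with lengths between $L/40$ and $L/20$. For each interval choose $x\in Z$ such that $||x|-r|\le L/10$ for all $r$ in it. For these $r$ set
\[
I_r=\partial B_r\cap B_L(x),\qquad\Gamma_r=\partial B_r\setminus I_r,\qquad\tau=\tau(x,L).
\]
By Lemma \ref{band} we can orient $\tau$ so that $\tau\cdot e_r>0$ on $I_r$. By \eqref{cone}, $\dist(\Gamma_r,Z)\ge L/10$, and so $1-v\le CL^{-\gamma}$ on $\Gamma_r$. At $\rho=L$ the right-hand side of \eqref{morrey} is bounded. Together with Lemma \ref{off}, this gives
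\begin{equation}\label{negl}
\int_{I_r}\big(v^2|\nabla u|^2+|\partial_\tau v|^2\big)+\int_{\Gamma_r}\big(s+(1-v)|\nabla u|^2\big)\le\ngl(r).
\end{equation}

Let $y\in\Gamma_r$. If $|y-x|\le cR$ with $c$ small, Lemma \ref{band} allows us to take the diameter for $(x,4|y-x|)$ radial, and $y$ lies in one of the banks. The two ends of $I_r$ lie in opposite banks. We use \eqref{jump} in this case, and the blow-downs when $|y-x|>cR$. It follows that the values of $u$ at the ends of $I_r$ differ by at least $\frac12\sqrt R$, and that
\[
|u|<N:=C\sqrt R\qquad\text{on }\Gamma_r .
\]

{\it Step 2: a lower bound for the elastic energy.} Take the scalar product of \eqref{force} with $\tau$. The vector $2\partial_ru\nabla u-|\nabla u|^2e_r$ has length $|\nabla u|^2$, so by \eqref{negl}
\[
D'(r)\ge\int_{\partial B_r}\big(s\,\tau\cdot e_r-2\partial_rv\,\partial_\tau v\big)\ge\int_{I_r}s\,\tau\cdot e_r-\ngl(r).
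\]
On $I_r$ we have $|\partial_\theta v|\le(\tau\cdot e_r)|\nabla v|+|\partial_\tau v|$, and hence
\[
|\partial_\theta G(v)|\le s\,\tau\cdot e_r+2\sqrt s\,|\partial_\tau v| .
\]
By \eqref{slice} and Step 1, $\int_{I_r}|\partial_\theta G(v)|\ge1-\ngl(r)$. Therefore $D'\ge1-\ngl$, and integration gives
\begin{equation}\label{Dlow}
D(R)/R\ge1-CR^{-\beta}.
\end{equation}

{\it Step 3: almost monotonicity.} Replace $u$ by $T_Nu$ in $B_r$, and $v$ by $\min(v,\dist(\cdot,I_r))$. This pair is admissible because $|u|<N$ on $\Gamma_r$. Minimality gives $D(B_r\cap\{|u|>N\})\le CL$.

Let $\bar u$ be the mean of $u$ on $\Gamma_r$. By \eqref{outer}, \eqref{negl} and the bound $|T_Nu-\bar u|\le2N$,
\[
\frac{D(r)}r\le\frac1r\int_{\partial B_r}v^2(T_Nu-\bar u)\,\partial_ru+\frac{CL}r\le\frac1r\int_{\Gamma_r}(u-\bar u)\,\partial_ru+\ngl(r).
\]
Also $D'(r)\ge\int_{\Gamma_r}|\nabla u|^2-\ngl(r)$. Hence $r(D/r)'\ge b-\ngl$, where
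\[
b(r)=\int_{\Gamma_r}\Big(\partial_ru-\frac{u-\bar u}{2r}\Big)^2+\int_{\Gamma_r}\Big(|\partial_\theta u|^2-\frac{(u-\bar u)^2}{4r^2}\Big).
\]
The second integral is non-negative, by Wirtinger's inequality on an arc of length at most $2\pi r$. Integrate from $R$ to infinity, using $D(r)/r\to1$ and \eqref{Dlow}:
\[
\int_R^\infty b(r)\,\frac{dr}r\le1-\frac{D(R)}R+CR^{-\beta}\le CR^{-\beta}.
\]
Thus $b$ is negligible.

{\it Step 4: the stress on a circle.} Parametrise $\Gamma_r$ by the angle $\varphi\in[-\lambda\pi,\lambda\pi]$ measured from $-x$, where $\lambda=1-O(L/R)$. Expand $u-\bar u$ in Neumann eigenfunctions, and write its first mode as $u_1=a(r)k_*\sqrt r\sin\frac\varphi{2\lambda}$. Then $|a|\le C$. All higher eigenvalues are at least $1/r^2$, so
\[
\int_{\Gamma_r}|\partial_\theta(u-u_1)|^2+\Big(\partial_ru-\frac{u_1}{2r}\Big)^2\le Cb(r).
\]
Let $U_r$ and $\nu(r)$ be the images of $U$ and $e_2$ under the rotation taking $-e_1$ to $x/|x|$. Put $\sigma=v^2\nabla u$. By the last inequality and \eqref{negl},
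\[
\kappa(r)=\int_{\partial B_r}|\sigma-a(r)\nabla U_r|^2
\]
is negligible.

{\it Step 5: the direction converges.} Both $\sigma$ and $\nabla U$ are divergence free in $\R^2$, and $\int_{B_r}\nabla U=\frac43k_*r^{3/2}e_2$. The function $M(r)=\int_{B_r}\sigma$ and its derivative can both be computed on the circle:
\[
M(r)=r\int_{\partial B_r}(\sigma\cdot e_r)\,e_r,\qquad rM'(r)=r\int_{\partial B_r}\sigma .
\]
Replacing $\sigma$ by $a\nabla U_r$ changes each expression by at most $Cr^{3/2}\sqrt\kappa$. For that field the second expression is $\frac32$ times the first. Therefore $m(r)=M(r)/(\frac43k_*r^{3/2})$ satisfies
\[
|m-a\nu|+|rm'|\le C\sqrt\kappa .
\]
Since $\sqrt\kappa$ is negligible, $m$ has a limit $m_\infty$, and $|m(r)-m_\infty|\le Cr^{-\beta}$.

By Lemma \ref{blow}, $|m_\infty|=1$, and after a rotation $m_\infty=e_2$. Up to a constant, each blow-down is then either $U$ or $-U(-\,\cdot)$. The directions of the points of $Z\cap(B_{4R}\setminus B_R)$ differ by $o(1)$, so only one of the two occurs. After a symmetry, it is $U$.

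Thus $r^{-1/2}u(r\,\cdot)-c(r)\to U$ locally uniformly off $K_*$, for some bounded function $c(r)$. Comparing the radii $r$ and $2r$ gives $c(2r)=c(r)/\sqrt2+o(1)$, so $c(r)\to0$. With Lemma \ref{off}, this proves (i).

{\it Step 6: the rate.} We now have $\nu\to e_2$. Hence, for large $r$,
\[
|a-1|^2+|\nu-e_2|^2\le C|a\nu-e_2|^2\le\ngl(r),
\]
and
\[
\int_{\partial B_r}|\sigma-\nabla U|^2\le C\big(\kappa+|a-1|^2+|\nu-e_2|\big)\le\ngl(r).
\]
Summing over dyadic annuli gives the first estimate in (iii).

Finally, $|\nu-e_2|$ is negligible. So every subinterval of $[R,2R]$ of length $R^{1-\beta/2}$ contains a radius with $|\nu-e_2|\le CR^{-\beta/2}$. The corresponding point $x\in Z$ lies within $CR^{1-\beta/2}$ of $K_*$. By \eqref{cone}, every point of $Z$ with modulus in that subinterval lies within $C(R^{1-\beta/2}+L)$ of $K_*$. This is the second estimate, with a smaller $\beta$.
\end{proof}

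\subsection{Convergence proofs}\label{p-conv}

\begin{proof}[Proof of Theorem \ref{inner}]
{\it Step 1: locating the tip.} By Proposition \ref{comp}(c), $Z_n\to\overline{J_f}$ along a subsequence. So there are terminal pairs $(x_n^0,\rho_n)$ with $x_n^0\to x_0$, $\rho_n\to0$ and $R_n=\rho_n/\eps_n\to\infty$. Rescale by $\eps_n$, keeping the notation.

Lemma \ref{prop}(b) produces terminal pairs $(x_n^i,2^{-i}R_n)$ until the radius drops below $r_1$. Let $x_n$ be the last centre, and move it to the origin. Then $0\in Z_n$ and $|x_n^i|\le2^{-i}R_n/5$. In the original variables, $x_n\to x_0$.

Let $r_n\to\infty$ with $r_n\le R_n$, and consider a limit of the rescalings by $r_n$ about $0$. The argument for Lemma \ref{prop}(b) applies to it in arbitrarily small discs near $0$. Hence
\begin{equation}\label{all}
\text{every such limit is a cracktip with vertex }0 .
\end{equation}

{\it Step 2: the limit pair.} By Lemma \ref{basic} we may assume that $v_n\to v$ locally uniformly and weakly in $H^1_\loc$, and that $E_n\rightharpoonup\mu$ with $\mu(B_r)\le Cr$ for $r\ge1$. We have $v(0)\le\frac12$. On each component of $\{v>0\}$ we may assume that $u_n$ converges up to constants, locally uniformly and weakly in $H^1_\loc$.

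Given radii $r_j\to\infty$, we can apply \eqref{all} and Lemma \ref{off} along indices $n_j$ that grow as fast as we like. This shows that for large $r$ there is a half-line $K_r$ from $0$ such that $v\ge1-o(1)$ on a set of the form
\[
O_r=\{y\in\overline B_{3r}:\dist(y,K_r)\ge o(r)\}.
\]
These sets are connected and overlap for comparable radii. So they lie in one component $\Omega_0$ of $\{v>0\}$. Subtract a constant from each $u_n$ so that $u_n$ converges on $\Omega_0$.

Along a subsequence, $u_n$ converges or tends to $\pm\infty$ on each other component. Let $P$ be the union of the components on which it diverges. Put $u=\lim u_n$ on $\{v>0\}\setminus P$, and $u=0$ elsewhere. Then $(u,v)$ is admissible, and its energy measure satisfies $E\le\mu$ by lower semicontinuity.

{\it Step 3: the set $P$ is thin.} Let $A_r=B_{2r}\setminus\overline B_r$. The same diagonal argument gives $S(A_r)\le r+o(r)$. It also shows that, up to constants, $r^{-1/2}u(r\,\cdot)$ is close to a cracktip with crack $K_r$, locally uniformly off $K_r$.

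So each circle about $0$ in $A_r$ contains an arc of length $o(r)$ with ends in $O_r$, at which the values of $u$ differ by at least $\sqrt r$. Apply \eqref{slice} on these arcs to the admissible pair $(u,v\one_{\Omega_0})$ and integrate. This gives $S(A_r\cap\Omega_0)\ge r-o(r)$, and hence $S(A_r\cap P)=o(r)$.

Fix $\delta\in(0,1)$. By averaging, there is an annulus $A=B_\rho\setminus\overline B_{\rho-\delta}\subset A_r$ with
\[
\mu(\overline A)\le C\delta,\qquad S(A\cap P)=o(1)\quad\text{as }r\to\infty .
\]
For large $r$ we have $v<\frac12$ on $A\cap P$. Otherwise, following a circle from $P$ to $\Omega_0$, we would find a point of $A\cap P$ where $v=\frac12$. H\"older continuity would then give $S(A\cap P)\ge c(\delta)>0$. It follows that $|A\cap P|\le CS(A\cap P)=o(1)$.

{\it Step 4: minimality.} Let $(u',v')$ be admissible and equal to $(u,v)$ outside a compact subset of a disc $B$. Apply Lemma \ref{glue} with $\eps=1$ to $(u_n,v_n)$ and $(u',v')$, using the annulus $A$. On $A\setminus P$ the function $m\phi$ tends to $0$ pointwise. Therefore
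\[
\mu(B_\rho)\le E_1(u',v';B_\rho)+C\delta+C\delta^{-2}|A\cap P| .
\]
Use $\mu\ge E$ on $B_\rho\setminus B$, then let $r\to\infty$ and finally $\delta\to0$. We obtain
\[
E(B)\le\mu(B)\le E_1(u',v';B).
\]
So $(u,v)$ is an entire minimiser, and it is non-trivial because $v(0)\le\frac12$. The choice $(u',v')=(u,v)$ gives $\mu=E$. Convergence of the energies upgrades the weak convergence in Step 2 to the strong convergence claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $(f_n,w_n)$ be the sequence that Theorem \ref{AT}(ii) associates with $U$ on $B_2$. Minimise $E_{\eps_n}(\cdot\,;B_2)$ among admissible pairs equal to $(f_n,w_n)$ outside $B_1$. By truncation we may restrict to $|u|\le2$.

Along a minimising sequence, $v$ and $vu$ are bounded in $H^1$. Where the limit of $v$ is positive, a subsequence of $u$ converges almost everywhere, and $v\nabla u=\nabla(vu)-u\nabla v$ converges weakly in $L^2$. So a minimiser $(u_n,v_n)$ exists.

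By Theorem \ref{AT}(i), a subsequence of $u_n$ converges to some $f\in SBV(B_2)$ with $f=U$ outside $B_1$ and $MS(f;B_2)\le MS(U;B_2)$. Extend $f$ by $U$. Since $U$ is minimal under compactly supported perturbations, so is $f$. By \cite{DCL} the jump set of $f$ is essentially closed, so $(f,\overline{J_f})$ is a global minimiser. It agrees with $U$ outside $B_1$, and Theorem \ref{MS} forces $f=U$. Theorem \ref{inner}, with $\Omega=B_1$ and $x_0=0$, now gives a non-trivial entire minimiser.
\end{proof}

\end{document}
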